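# REGULAR STEIN NEIGHBORHOODS OF HOLOMORPHICALLY CONVEX SURFACES

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. Surfaces with a regular Stein neighborhood basis
2. Plurisubharmonic functions vanishing on a surface
3. Geodesic distance in the fibers of a holomorphic function
4. Construction of the neighborhoods
5. The index of an isolated complex point

References

### Abstract

We prove that a smooth closed real surface $M$ embedded in a complex surface has a regular basis of smoothly bounded Stein neighborhoods if and only if it is holomorphically convex in some Stein neighborhood. The surface is not perturbed, and nothing is assumed about its set of complex points. The neighborhoods can be chosen strongly pseudoconvex and diffeomorphic to the normal disc bundle. The same criterion holds for immersed surfaces with generic double points. In particular, every embedded surface with only hyperbolic complex points has such a basis. We also show that an isolated complex point of a surface with a Stein neighborhood basis has nonpositive index. This answers two questions of Forstnerič.

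## Introduction

A Stein neighborhood of a compact set is most useful when its topology is known. For a totally real submanifold, thin tubes are Stein and retract onto the submanifold. A closed real surface in a complex surface, however, usually has complex points, and the tubes need not be pseudoconvex near them.

Forstnerič [F2, Theorem 1.1] proved that a closed surface with nonpositive Lai indices acquires a regular basis of smoothly bounded Stein neighborhoods after a $\mathcal C^0$-small isotopy. The isotopy brings each complex point to the form $w=\bar z^2$ and each double point to the form $\mathbb R^2\cup i\mathbb R^2$. He asked whether arbitrary hyperbolic points can be allowed [F2, Remark 1 after Theorem 2.2]. He also asked whether a regular Stein basis forces each isolated complex point to have nonpositive index [F2, Problem 2].

Later work enlarged the list of local models. Slapar [Sl] treated *flat* hyperbolic points, and the unions $\mathbb R^2\cup(A+iI)\mathbb R^2$ with $A$ traceless and diagonalizable over $\mathbb R$. Starčič [St1, St2] treated double points of this form with $A$ small. To my knowledge these are the best results for a surface which is not allowed to move. They rest on explicit defining functions, as does the recent construction of Slapar and Strle [SS] for a four-sphere in $\mathbb C^4$. In another direction, Gompf [Go] dispenses with the index condition by using topological isotopies, at the cost of the smoothness of the surface.

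Our main result, Theorem 1.1, replaces the local models by a condition which is necessary and sufficient. It allows degenerate complex points, curves of complex points, and open pieces of complex curves. It gives a positive answer to the first question (Corollary 1.2) and a stable form of Forstnerič's theorem (Corollary 1.3).

Theorem 1.4 answers the second question, even for Stein neighborhood bases which are not regular. Complex points of positive index were known to have nontrivial local hulls under additional hypotheses on the Taylor expansion, by the work of Bishop [Bi], Wiegerinck [Wg] and Bharali [Bh].

Both theorems come from one construction. We foliate a neighborhood of the complex points by holomorphic discs transverse to the surface. On each disc we put a metric with conformal factor $e^{2tu}$, where $u\ge0$ is plurisubharmonic and vanishes on the surface. These metrics have nonpositive curvature, so their geodesic balls are discs, whatever the critical points of $u$ may be. We show that the Levi form of the geodesic distance has a lower bound independent of $t$ (Proposition 3.2), and then let $t\to\infty$.

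This step was suggested by the plurisubharmonicity of the length of closed geodesics in holomorphic families of Riemann surfaces, due to Wolpert [Wo]; see also Axelsson and Schumacher [AS]. Here the geodesics start on a section which is not holomorphic. The patching along the totally real part of the surface follows [F2] and [Sl].

## 1. Surfaces with a regular Stein neighborhood basis

Throughout, $X$ is a complex surface and smooth means $\mathcal C^\infty$. A point $p$ of a real surface $S\subset X$ is *complex* if $T_pS$ is a complex line, and *totally real* otherwise. Near a complex point, $S$ is a graph $w=f(z)$ in holomorphic coordinates, and its complex points are the zeros of $f_{\bar z}$. The *index* $I(p;S)$ of an isolated complex point is the winding number of $f_{\bar z}$ around it. A nondegenerate zero of $f_{\bar z}$ is *elliptic* if its index is $1$ and *hyperbolic* if its index is $-1$.

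The following notion is taken from [F2].

**Definition.** A basis $\{\Omega_\epsilon\}_{0<\epsilon<\epsilon_0}$ of open neighborhoods of a compact set $M$ is *regular* if, for every $\epsilon$,
$$\Omega_\epsilon=\bigcup_{t<\epsilon}\Omega_t,\qquad \overline\Omega_\epsilon=\bigcap_{t>\epsilon}\Omega_t,$$
and $M$ is a strong deformation retract of $\Omega_\epsilon$.

We call $M\subset X$ an *admissible surface* if it is the image of a smooth immersion of a closed real surface with finitely many multiple points, and at each multiple point:

- the tangent planes of the sheets are totally real and pairwise transverse;
- their union meets a closed ball about the origin in a polynomially convex set.

*Every embedded closed surface is admissible*, whether orientable or not. A transverse pair of totally real planes is linearly equivalent to $\mathbb R^2\cup(A+iI)\mathbb R^2$ for a real matrix $A$. By Weinstock [We], it satisfies the second condition unless $A$ has a purely imaginary eigenvalue of modulus greater than one, that is, unless $\operatorname{tr}A=0$ and $\det A>1$. Thus the image of a generic immersion is admissible.

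We say that $M$ is *locally polynomially convex* at $p$ if, in some holomorphic chart, it meets a closed ball centered at $p$ in a polynomially convex set.

**1.1 Theorem.** *For an admissible surface $M\subset X$ the following are equivalent.*

*(a) $M$ has a regular basis of smoothly bounded Stein neighborhoods.*

*(b) $M$ is $\mathcal O(U)$-convex in some open Stein neighborhood $U$.*

*(c) There are a Stein neighborhood $\Omega$ of $M$ and a smooth proper plurisubharmonic function $\rho\colon\Omega\to[0,1)$ with $\rho^{-1}(0)=M$, which on $\Omega\setminus M$ is strongly plurisubharmonic and has no critical points.*

*If the set of complex points of $M$ is finite, or merely totally disconnected, these conditions are also equivalent to:*

*(d) $M$ is locally polynomially convex at each of its complex points.*

*If $M$ is embedded, the function in (c) can be chosen so that each pair $(\{\rho\le\epsilon\},M)$, $0<\epsilon<1$, is diffeomorphic to the normal disc bundle of $M$ with its zero section.*

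The proof is given in Section 4. A surface is locally polynomially convex at every hyperbolic point, by Forstnerič and Stout [FS]. Hence we obtain:

**1.2 Corollary.** *An admissible surface all of whose complex points are hyperbolic has a regular basis of strongly pseudoconvex Stein neighborhoods.*

Any other criterion for local polynomial convexity can be used in the same way. For example, isolated parabolic points of index $-1$ may be allowed, by Jöricke [J].

**1.3 Corollary.** *Let $\iota\colon S\to X$ be an immersion of a closed connected surface whose Lai indices satisfy $I_\pm(\iota)\le0$, or $I(\iota)\le0$ if $S$ is unorientable. Every $\mathcal C^0$-neighborhood of $\iota$ contains a nonempty $\mathcal C^2$-open set of smooth immersions, regularly homotopic to $\iota$, whose images satisfy (a)–(c). If $\iota$ is an embedding, they can be chosen to be embeddings isotopic to $\iota$.*

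*Proof.* By [F2, Theorem 2.1], $\iota$ has such an approximation with only hyperbolic complex points, and with no multiple points other than double points with $A=0$. A $\mathcal C^2$-small perturbation of it is still admissible and has only hyperbolic complex points. Apply Corollary 1.2. ∎

The next theorem is proved in Section 5. It solves Problem 2 of [F2], and its proof uses no gauge theory.

**1.4 Theorem.** *Let $p$ be an isolated complex point of a smooth real surface $S\subset X$. If some compact neighborhood of $p$ in $S$ has a basis of Stein neighborhoods in $X$, then $I(p;S)\le0$. In particular, $S$ is never locally polynomially convex at an isolated complex point of positive index.*

*Remarks.* 1. Our proofs of (a)⇒(b)⇒(d) apply to any compact set. Forstnerič [F1] found a smooth disc with one complex point which has a Stein neighborhood basis but is not locally polynomially convex. So the hypothesis of Theorem 1.4 is strictly weaker than local polynomial convexity.

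2. Unlike the function in [F2], our function $\rho$ does not vanish quadratically on $M$.

*Problem.* Does (b) imply (a) in the presence of the exceptional double points, those with $\operatorname{tr}A=0$ and $\det A>1$? Our argument does not cover them.

## 2. Plurisubharmonic functions vanishing on a surface

We write $L_u$ for the Levi form of $u$. Thus $L_u(V)=V\bar Vu$ for a $(1,0)$-vector $V$ with constant coefficients in a holomorphic chart. Cutoff functions are smooth and take values in $[0,1]$.

We use two standard facts about a compact set $K$ in a Stein manifold $U$; see [H] and [S, Theorem 1.3.8].

- **(S1)** If $K$ is $\mathcal O(U)$-convex, it is the zero set of a smooth plurisubharmonic function $u_0\ge0$ on $U$ which is strongly plurisubharmonic off $K$.
- **(S2)** The $\mathcal O(U)$-hull of $K$ equals its hull with respect to plurisubharmonic functions on $U$.

A smooth function $q\ge0$ vanishing on a surface $M$ is *nondegenerate* at $x\in M$ if the kernel of its real Hessian at $x$ is $T_xM$. Near such a point, $q>0$ and $dq\ne0$ off $M$. At a totally real point, nondegeneracy is equivalent to $L_q>0$. Since $q$ and $dq$ vanish on $M$, nondegeneracy is preserved when such functions are patched by a partition of unity.

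We fix the smooth convex function $\Lambda$ with $\Lambda(s)=0$ for $s\le0$ and $\Lambda'(s)=\exp(-s^{-1/5})$ for $s>0$.

**2.1 Lemma.** *Let $M$ be a closed subset of a complex surface, and let $E\subset M$ be a compact set such that $M\setminus E$ is a smooth totally real surface. Let $q$ be defined near $M\setminus E$ and nondegenerate along it. For every open set $N\supset E$ there is a smooth plurisubharmonic function $b\ge0$ near $M$ which vanishes on $M$, vanishes near $E$, and equals $q$ outside a compact subset of $N$.*

*Proof.* Choose cutoff functions $\chi$ and $\sigma$ such that $\chi=1$ near $E$, $\sigma=0$ near $\operatorname{supp}\chi$, and both $\chi$ and $1-\sigma$ have compact support in $N$. For small $\epsilon>0$ the function $q-\epsilon\chi$ is strongly plurisubharmonic along $M\setminus E$. Put $\theta=e^{-1/\sigma}$, with $\theta=0$ where $\sigma=0$, and set
$$b_0=\theta q+\Lambda(q-\epsilon\chi)\quad\text{on }\{q<\epsilon\}.$$
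This function vanishes where $\chi=1$, so it extends by zero to a neighborhood of $E$. It vanishes on $M$.

The function $b_0$ is plurisubharmonic near the points of $M\setminus\operatorname{supp}\sigma$. Near a point of $M\cap\operatorname{supp}\sigma$ we have $\chi=0$, $L_q\ge c>0$ and $|dq|\le C\sqrt q$ in local coordinates. There the least eigenvalue of $L_{b_0}$ is at least
$$\theta\bigl(c-C\sqrt q\,\sigma^{-2}-Cq\,\sigma^{-4}\bigr)+c\Lambda'(q),$$
where the first term is zero if $\sigma=0$.

For a suitable $c_1>0$, the first term is nonnegative when $q\le c_1\sigma^4$. When $q>c_1\sigma^4$, it is at least
$$-C'e^{-1/(2\sigma)}\ge -C'\exp(-c_2q^{-1/4})$$
for some $c_2>0$, and $c\Lambda'(q)$ dominates this for small $q$. Hence $b_0$ is plurisubharmonic near $M$.

Finally, $b_0$ is nondegenerate at the points of $M$ where $\sigma>0$. Take $b=\chi_1b_0+(1-\chi_1)q$, where the cutoff $\chi_1$ has compact support in $N$ and equals one near $\operatorname{supp}(1-\sigma)$. ∎

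At a multiple point we use a homogeneous model function, as in [F2] and [St1]. We obtain it by averaging over dilations, so no explicit Levi form has to be computed.

**2.2 Lemma.** *Near a multiple point $p$ of an admissible surface $M$ there is a plurisubharmonic $\mathcal C^2$ function $v\ge0$ with zero set $M$, which is smooth and strongly plurisubharmonic off $p$ and satisfies $dv\ne0$ off $M$.*

*Proof.* Use coordinates with $p=0$. Let $P=\bigcup P_j$ be the union of the tangent planes, and let $Z=\{1/2\le|x|\le1\}$.

Lemma 2.1 gives a function $b$ for the set $P$, with $E=\{0\}$ and $N=\{|x|<1/4\}$. Let $\chi$ be a cutoff equal to one near $P$ and supported in the domain of $b$. Let $u_0$ be given by (S1) for $P\cap\{|x|\le3\}$. Choose $\delta>0$ so small that:

- $\chi=1$ near $\{u_0\le2\delta,\ |x|\le3\}$;
- on $Z\cap\{u_0\le2\delta\}$, the function $b$ is strongly plurisubharmonic and is positive off $P$.

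For large $C$, the function $\chi b+C\Lambda(u_0-\delta)$ is plurisubharmonic on $\{|x|<3\}$. It vanishes on $P$ and near $0$. On $Z$ it is strongly plurisubharmonic, and positive off $P$. Multiply it by a cutoff which equals one on $\{|x|\le2\}$ and is supported in $\{|x|<3\}$, and call the result $g$. Put
$$v_0(x)=\int_0^\infty g(sx)\,s^{-k-1}\,ds .$$
This function is homogeneous of degree $k$, smooth off $0$, and has zero set $P$. By Euler's identity, $dv_0\neq0$ off $P$. On the unit sphere, the least eigenvalue of $L_{v_0}$ is at least
$$c\int_{1/2}^1s^{1-k}ds-C'\int_2^3s^{1-k}ds,$$
with $c,C'>0$ independent of $k$. Fix $k\ge3$ so that this is positive.

The sheets of $M$ are graphs $\{y+h_j(y):y\in P_j\}$, where $h_j(y)\in P_j^\perp$ is smooth and $O(|y|^2)$. Let $\pi_j$ be the orthogonal projection onto $P_j$. Choose cutoffs $\chi_j$ on the unit sphere with disjoint supports, such that $\chi_j=1$ near $P_j$. Set
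$$\Phi(x)=x-\sum_j\chi_j(x/|x|)\,h_j(\pi_jx),\qquad \Phi(0)=0,\qquad v=v_0\circ\Phi .$$
If $x\ne0$ is small and $\Phi(x)\in P_j$, then $\chi_j(x/|x|)=1$. It follows that $\Phi^{-1}(P)=M$ near $0$.

As $s\to0$, the maps $s^{-1}\Phi(sx)$ tend to the identity in $\mathcal C^2(Z)$. Hence $s^{-k}v(sx)\to v_0(x)$ in $\mathcal C^2(Z)$. So in a punctured neighborhood of $0$, the map $\Phi$ is a local diffeomorphism and $v$ is strongly plurisubharmonic. Since $k\ge3$, the function $v$ is $\mathcal C^2$ at $0$. ∎

Let $M$ be admissible. Denote by $Q$ its finite set of multiple points and by $E$ its compact set of complex points. These sets are disjoint.

By a *defining function* we mean a function $q\ge0$ near $M$ with zero set $M$ which is smooth off $Q$, is nondegenerate along $M\setminus Q$, and agrees near $Q$ with the functions of Lemma 2.2. Such functions exist by a partition of unity. In a neighborhood of $M$ we have $dq\ne0$ off $M$. In a neighborhood of $M\setminus E$ we have $L_q>0$ off $Q$.

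**2.3 Lemma.** *Let $q$ be a defining function. Suppose that, near $E$, the set $M$ is the zero set of a smooth plurisubharmonic function $u_0\ge0$. Then for every open set $N\supset E$ there is a plurisubharmonic $\mathcal C^2$ function $u\ge0$ near $M$ which is smooth off $Q$, has zero set $M$, and equals $q$ near $M\setminus N$.*

*Proof.* Shrink $N$ so that it misses $Q$ and lies in the domain of $u_0$. Choose an open set $N'$ with $E\subset N'\Subset N$. Apply Lemma 2.1 in $X\setminus Q$ with the neighborhood $N'$, and extend the resulting function $b$ by $q$ near $Q$.

Put $u=b+\chi u_0$, where $\chi$ is a cutoff with compact support in $N$ which equals one near $\overline{N'}$. Near $M\cap\overline{N'}$ this is a sum of plurisubharmonic functions, with zero set $M$. At the other points of $M\setminus Q$ it is nondegenerate, and near $Q$ it equals $q$. ∎

## 3. Geodesic distance in the fibers of a holomorphic function

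We first find a holomorphic foliation transverse to the surface near all of its complex points. For finite $E$ the next lemma is trivial. The general case uses the $\bar\partial$-correction familiar from Mergelyan's theorem.

**3.1 Lemma.** *Let $S\subset\mathbb C^n$ be a smooth real surface, and let $E\subset S$ be a compact set of points at which the tangent plane is a complex line. There is a holomorphic function $z$ near $E$ in $\mathbb C^n$ with $dz|_{T_xS}\ne0$ for all $x\in E$.*

*Proof.* Let $R\supset E$ be the open subset of $S$ on which the standard Kähler form restricts to a nonzero form. This form orients $R$, and the induced metric then makes $R$ a Riemann surface. By Stokes' theorem, $R$ has no compact component. The inclusion $\iota\colon R\to\mathbb C^n$ satisfies $\bar\partial\iota=0$ on $E$.

By Gunning and Narasimhan [GN], there is $\zeta\in\mathcal O(R)$ without critical points. A prime will denote $\partial/\partial\zeta$.

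*Holomorphic approximation of $\iota$.* Let $E_\delta$ be the $\delta$-neighborhood of $E$ in $R$. Choose a cutoff $\chi_\delta$ supported in $E_{2\delta}$, with $\chi_\delta=1$ on $E_\delta$ and $|d\chi_\delta|\le C/\delta$. The form $\alpha_\delta=\chi_\delta\bar\partial\iota$ is $O(\delta)$ and has uniformly bounded first derivatives. It vanishes outside $E_{2\delta}\setminus E$, whose area tends to zero. Therefore
$$\|\alpha_\delta\|_{L^4}=o(\delta),\qquad\|\alpha_\delta\|_{\mathcal C^{1/2}}=O(\delta^{1/2}).$$

On a fixed relatively compact neighborhood of $E$, let $T$ be the solution operator for $\bar\partial$ given by a Cauchy kernel of $R$ [BS]. On forms supported in a fixed compact subset, it is bounded from $L^4$ to $\mathcal C^0$ and from $\mathcal C^{1/2}$ to $\mathcal C^1$. So $\iota_\delta=\iota-T\alpha_\delta$ is holomorphic on $E_\delta$, and
$$\|\iota_\delta-\iota\|_{\mathcal C^0}=o(\delta),\qquad \|\iota_\delta-\iota\|_{\mathcal C^1}\to0.\tag{3.1}$$

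*A transverse bundle.* Let $\mathcal A$ be the closure in $\mathcal C(E)$ of the functions holomorphic near $E$ in $R$. Every character of $\mathcal A$ is evaluation at a point of $E$. Indeed, any other character would annihilate finitely many functions which are holomorphic and have no common zero in a neighborhood of $E$. That neighborhood is Stein, so these functions generate the unit ideal, a contradiction.

By (3.1), the components of $\iota'|_E$ belong to $\mathcal A$. They have no common zero, so they generate the unit ideal of $\mathcal A$. Approximating the coefficients, we get a holomorphic map $c$ from a neighborhood of $E$ in $R$ to $\mathbb C^n\setminus\{0\}$ with $\sum c_j\iota_j'\ne0$ on $E$.

*The projection.* On the holomorphic vector bundle $\{(x,\eta):\sum c_j(x)\eta_j=0\}$ consider the maps
$$\Psi_\delta(x,\eta)=\iota_\delta(x)+\eta,\qquad\text{where }\iota_0=\iota .$$
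The map $\Psi_0$ is a diffeomorphism from a neighborhood of $E\times\{0\}$ onto a neighborhood of $E$ in $\mathbb C^n$. By (3.1), for small $\delta$ the inverses $\Psi_\delta^{-1}$ exist on a fixed smaller neighborhood. They converge to $\Psi_0^{-1}$ in $\mathcal C^1$, and differ from it uniformly by $o(\delta)$.

Let $\pi_\delta$ be the $R$-component of $\Psi_\delta^{-1}$. Since $\pi_0$ is the identity on $R$ near $E$, for small $\delta$ we have $\pi_\delta(E)\subset E_\delta$, and $d\pi_\delta|_{T_xS}$ is invertible for $x\in E$. The map $\pi_\delta$ is holomorphic on the neighborhood $\pi_\delta^{-1}(E_\delta)$ of $E$. Take $z=\zeta\circ\pi_\delta$. ∎

We turn to the main estimate. Let $f$ be a smooth function on an open set $G\subset\mathbb C$, and let $W\subset\mathbb C^2$ be an open set containing its graph $\Gamma$. Let $\varphi_0$ and $u$ be smooth plurisubharmonic functions on $W$, with
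$$u\ge0,\qquad u|_\Gamma=0 .$$
Put $\varphi=\varphi_0+u$, and give each fiber $W_z=\{w:(z,w)\in W\}$ the metric $e^{2\varphi}|dw|^2$.

These metrics have nonpositive curvature. Hence the fiberwise exponential map
$$\operatorname{Exp}(z,\eta)=(z,\exp_{f(z)}\eta)$$
is a local diffeomorphism on its whole domain. We use it to pull back the complex structure, so that $(z,w)$ become local holomorphic coordinates on that domain. Let $D(z,\eta)$ be the length of the tangent vector $\eta$. Thus $D$ is the length of the geodesic from $f(z)$ to $w$.

**3.2 Proposition.** *For each compact set $K\subset G$ there is a constant $C>0$, depending only on $K$, $f$ and $\varphi_0$ and not on $u$, such that*
$$D_w\ne0,\qquad D_{w\bar w}>0,\qquad L_D\ge-C|dz|^2$$
*whenever $z\in K$ and $\eta\ne0$. Consequently $D+A|z|^2$ is strongly plurisubharmonic at these points for every $A>C$.*

*Proof.* Put $\mu=D_w$. By the Gauss lemma, $D$ has gradient of length one on each fiber. This means that
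$$2|\mu|=e^{\varphi}.\tag{3.2}$$
In geodesic polar coordinates the metric is $ds^2+J^2d\theta^2$, with $J(0)=0$, $J_s(0)=1$ and $J_{ss}\ge0$. The Laplacian of $D$ is $J_s/J>0$, so $D_{w\bar w}>0$.

For $\beta\in\mathbb C$ let $V=\partial_z+\beta\partial_w$ and $H^\beta=V\bar VD$. We must bound from below the smooth function
$$m=\min_\beta H^\beta=D_{z\bar z}-\frac{|D_{z\bar w}|^2}{D_{w\bar w}}.$$
The minimum is attained when $\partial H^\beta/\partial\beta=\bar V\mu=0$.

*Step 1: $m$ is nondecreasing along the geodesics issuing from $\Gamma$.* Parametrized by arc length $s$, these geodesics are the gradient lines of $D$. By (3.2), their velocity is $2e^{-2\varphi}\bar\mu=1/(2\mu)$. So the derivative of a real function $H$ along them is $\operatorname{Re}(H_w/\mu)$.

Fix $\beta$, and apply the real operator $V\bar V$ to the identity $\operatorname{Re}\log(2\mu)=\varphi$. Since $V\bar V\mu=H^\beta_w$, we get
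$$\frac{dH^\beta}{ds}=L_\varphi(V)+\operatorname{Re}\frac{(V\mu)(\bar V\mu)}{\mu^2}.\tag{3.3}$$
At a given point, take the minimizing $\beta$. The last term of (3.3) vanishes there. The function $H^\beta-m$ is nonnegative and vanishes at the point, so its derivative vanishes too. Hence $dm/ds=L_\varphi(V)\ge0$.

*Step 2: the initial value.* Let $\xi(z,w)\in\mathbb C$ be the geodesic normal coordinate centered at $f(z)$ for the metric $e^{2\varphi_0}|dw|^2$. It is smooth near $\Gamma$, and we normalize it so that $\xi_w>0$ and $\xi_{\bar w}=0$ on $\Gamma$. Put $r=|\xi|$.

For small $\eta$, both $r$ and $D$ are Riemannian distances from $f(z)$, and their squares are smooth. Since $0\le u=O(r^2)$, we have $r\le D\le r+O(r^3)$. So the smooth function $D^2-r^2$ is $O(r^4)$, and $h=(D^2-r^2)/r^2$ satisfies $\nabla^jh=O(r^{2-j})$ for $j\le2$. From $D=r\sqrt{1+h}$ we obtain
$$\nabla^2(D-r)=O(r).\tag{3.4}$$
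The constant in (3.4) may depend on $u$.

With $\omega=\xi/r$, differentiation of $r^2=\xi\bar\xi$ gives
$$V\bar Vr=\frac{|\bar\omega\,V\xi-\omega\,V\bar\xi|^2}{4r}+\operatorname{Re}\bigl(\bar\omega\,V\bar V\xi\bigr).$$
Near $\Gamma$ and over $K$, there are constants $c,C_1>0$ depending only on $K$, $f$ and $\varphi_0$ such that
$$|\bar\omega V\xi-\omega V\bar\xi|\ge c|\beta|-C_1,\qquad |V\bar V\xi|\le C_1(1+|\beta|^2).$$
By (3.4), for all sufficiently small $r$ and all $\beta$,
$$H^\beta\ge\frac{\max(c|\beta|-C_1,0)^2}{4r}-(C_1+1)(1+|\beta|^2).$$
If $r$ is small enough, the right side is positive for all $|\beta|\ge2C_1/c$. For the remaining $\beta$ it is at least $-C$, where $C=(C_1+1)(1+4C_1^2/c^2)$.

Thus $m\ge-C$ on an initial segment of each geodesic. The length of that segment depends on $u$, but $C$ does not. By Step 1, the bound holds on the whole geodesic. ∎

## 4. Construction of the neighborhoods

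*Proof of Theorem 1.1, (b)⇒(c).* Replace $X$ by $U$ and embed it as a closed complex submanifold of $\mathbb C^n$.

*Step 1: a tubular neighborhood.* Let $z$ be the function of Lemma 3.1 for the set $E$ of complex points. Choose relatively open sets
$$E\subset G_0\Subset G_1\Subset G_2\Subset M\setminus Q$$
such that $z|_M$ is a local diffeomorphism near $\overline G_2$. There the level curves of $z$ are transverse to $M$.

Give these curves the metric $g$ induced from $\mathbb C^n$. Their exponential maps, centered on $M$, define a tubular neighborhood of $M$ near $\overline G_2$. Extend it, without changing it over $\overline G_2$, to a smooth tubular neighborhood of $M\setminus Q$ with a bundle metric. We write its points as $(x,\xi)$, where $\xi$ is a normal vector at $x$.

Choose a defining function $q$ which equals $|\xi|^2$ outside a small closed neighborhood of $Q$ disjoint from $\overline G_2$. By (S1) and Lemma 2.3, there is a plurisubharmonic function $u\ge0$ with zero set $M$ which equals $q$ near $M\setminus G_0$. For small $r>0$ put
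$$W=\{q<r^2\},\qquad W_j=\{(x,\xi):x\in G_j,\ |\xi|<r\}\subset W.$$
We fix $r$ so small that:

- $\overline W$ is compact, $u$ is defined near it, and $dq\ne0$ on $\overline W\setminus M$;
- on the closure of $W\setminus W_0$ we have $u=q$, and $L_q>0$ off $Q$;
- $\overline G_2$ is covered by finitely many open sets, over each of which the tube lies in a holomorphic chart $(z,w)$ in which $M$ is a graph.

In these charts $g=e^{2\varphi_0}|dw|^2$, where
$$\varphi_0=\tfrac12\log\sum_j|\partial y_j/\partial w|^2$$
and $y_1,\dots,y_n$ are the coordinates of $\mathbb C^n$. The function $\varphi_0$ is smooth and plurisubharmonic.

*Step 2: the distance functions.* For $t>0$ put
$$h_t(s)=\int_0^se^{t\sigma^2}d\sigma .\tag{4.1}$$
On $W_2$, let $D_t(x,\xi)$ be the distance from $(x,0)$ to $(x,\xi)$ within the fiber, in the metric $e^{2tu}g$. On $W\setminus W_0$, put $D_t=h_t(\sqrt q)$. The definitions agree on $W_2\setminus W_0$, because there $u=|\xi|^2$ and $|\xi|$ is the $g$-distance from the center of the fiber.

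The function $D_t$ is continuous, and it is continuous and nondecreasing in $t$. As $t\to\infty$, it tends to infinity uniformly outside each neighborhood of $M$. Indeed, a path in a fiber from the center to $\{|\xi|\ge\epsilon\}$ crosses the annulus $\{\epsilon/2\le|\xi|\le\epsilon\}$, on which $u$ has a positive lower bound.

Let $A$ exceed the constants of Proposition 3.2 for a finite cover of $\overline G_1$ by compact pieces of our charts. The same $A$ serves for all the weights $tu$. Choose a cutoff $\chi$ on $M$ with compact support in $G_2$ and with $\chi=1$ on $G_1$. Put
$$\psi=A\chi(x)|z|^2-B\ \text{ on }W_2,\qquad\psi=-B\ \text{ on }W\setminus W_2,$$
where $B$ is so large that $\psi\le-1$. The function $\psi$ is smooth, and constant on the fibers. Define
$$F_t=D_t+\psi,\qquad U_t=\{y\in W:F_t(y)<0\}.$$
The $U_t$ are neighborhoods of $M$ which shrink to $M$. On $\{F_t=0\}$ we have $1\le D_t\le B$.

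*Step 3: smoothness and monotonicity.* Let $t$ be so large that $D_t>B+1$ on $\{q\ge r^2/4\}$. Identify a fiber of $W_2$ conformally with the unit disc. To the logarithm of its conformal factor, add a smooth radial subharmonic function which vanishes on $\{|\xi|\le r/2\}$ and grows rapidly at the boundary. The resulting metric is complete and has nonpositive curvature. Its ball of radius $B+1$ about the center is unchanged.

By the Cartan–Hadamard theorem, the exponential map of $e^{2tu}g$ is therefore a diffeomorphism from $\{|\eta|<B+1\}$ onto the set $\{D_t<B+1\}$ in the fiber. It depends smoothly on $x$ and $t$. So, where $0<D_t<B+1$, the function $D_t(y)$ is smooth in $(t,y)$, and over $G_2$ it is the function of Proposition 3.2.

On this set
$$\partial_tD_t>0.\tag{4.2}$$
Off $W_0$ this follows from (4.1). On $W_2$, let $\gamma$ be the minimizing geodesic from the center to $y$ at time $t$. Its length at time $t'$ is at least $D_{t'}(y)$, with equality for $t'=t$. Comparing derivatives gives $\partial_tD_t(y)=\int_\gamma u\,ds>0$.

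Also $dF_t\ne0$ on $\{F_t=0\}$. On $W_2$, the differential of $F_t$ along the fiber is that of $D_t$. Elsewhere $\psi$ is locally constant and $dq\neq0$.

*Step 4: pseudoconvexity.* We claim that $L_{F_t}>0$ on $\{F_t=0\}$ for all large $t$. On $W_1$ this is Proposition 3.2.

On $W\setminus\overline W_0$ we have $D_t=k_t(q)$, where $k_t(s)=h_t(\sqrt s)$. Here
$$k_t'(q)=\frac{e^{tq}}{2\sqrt q},\qquad k_t''(q)=\Bigl(t-\frac1{2q}\Bigr)k_t'(q).$$
On $\{F_t=0\}$ we have $1\le D_t\le\sqrt q\,e^{tq}$. For $t\ge2$ this forces $tq\ge1/2$, and it also gives $k_t'(q)\ge1/(2q)$. Hence
$$L_{F_t}\ge\frac1{2q}L_q+L_\psi .$$
Off $W_2$ we have $L_\psi=0$ and $L_q>0$. On $W_2\setminus\overline W_0$, the form $L_\psi$ is bounded and $L_q$ is uniformly positive. Since $q\to0$ uniformly on $\{F_t=0\}$ as $t\to\infty$, the claim follows.

*Step 5: the function $\rho$.* Choose $t_0$ so that Steps 3 and 4 apply for all $t\ge t_0$. By (4.2), each $y\in U_{t_0}\setminus M$ determines a unique $\tau(y)>t_0$ with $F_{\tau(y)}(y)=0$. The function $\tau$ is smooth, with $d\tau=-dF_t/\partial_tF_t\ne0$, and
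$$U_t=M\cup\{\tau>t\}.$$
The map $\tau\colon U_{t_0}\setminus M\to(t_0,\infty)$ is proper, and $\tau$ tends to infinity at $M$. By Step 4, $-L_\tau$ is positive on the complex tangent lines of the level sets of $\tau$.

Fix $t_1>t_0$. By properness, there is a smooth function $a\ge1$ on $[t_1,\infty)$ such that $-L_\tau+a(\tau)|\partial\tau|^2>0$ on $\{\tau\ge t_1\}$. Put
$$\kappa(t)=\int_t^\infty\exp\Bigl(-\int_{t_1}^sa\Bigr)ds .$$
Let $\rho_1=\kappa(\tau)$ off $M$ and $\rho_1=0$ on $M$. This function is continuous. Off $M$ it is smooth, has no critical points, and satisfies
$$L_{\rho_1}=|\kappa'(\tau)|\bigl(-L_\tau+a(\tau)|\partial\tau|^2\bigr)>0.$$

Each function $\Lambda(\rho_1-1/j)$ is smooth on $\overline U_{t_1}$. If the numbers $\epsilon_j>0$ decrease fast enough, then
$$\rho=\sum_{j\ge1}\epsilon_j\Lambda(\rho_1-1/j)$$
is smooth as well. It is a convex function of $\rho_1$ whose derivative is positive for $\rho_1>0$. Multiply it by a constant so that it equals one on the boundary of $\Omega=U_{t_1}$.

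The domain $\Omega$ is Stein by Grauert's theorem, since $|y|^2+1/(1-\rho)$ is a strongly plurisubharmonic exhaustion function. This proves (c).

The sublevel sets of $\rho$ are the domains $U_t$. Suppose that $M$ is embedded. Over $G_2\setminus G_0$, the exponential map of Step 3 sends $\eta\neq0$ to its positive multiple $\xi$ with $h_t(|\xi|)=|\eta|$. This formula extends it over all of $M$. The extension maps the disc bundle $\{|\eta|\le-\psi(x)\}$ diffeomorphically onto $\overline U_t$ and is the identity on $M$. This proves the last assertion of the theorem. ∎

*Proof of (c)⇒(a).* The sets $\Omega_\epsilon=\{\rho<\epsilon\}$ form a basis of smoothly bounded, strongly pseudoconvex Stein neighborhoods. They satisfy the two continuity conditions in the definition, because $d\rho\neq0$ off $M$.

The set $M$ is a finite CW complex, hence an absolute neighborhood retract. So for small $\delta>0$, the inclusion $\Omega_\delta\to\Omega_\epsilon$ is homotopic relative to $M$ to a retraction onto $M$. The flow of $-\nabla\rho$ fixes $M$ and carries $\Omega_\epsilon$, within itself, into $\Omega_\delta$ in finite time. The two homotopies together give a strong deformation retraction. ∎

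*Proof of (a)⇒(b).* This is a form of the continuity argument of Docquier and Grauert [DG]. Fix $U=\Omega_\epsilon$ and let $K$ be the $\mathcal O(U)$-hull of $M$. Since $K$ is compact,
$$s=\inf\{t:K\subset\Omega_t\}<\epsilon .$$
It suffices to show that $s=0$. Suppose that $s>0$.

Embed $U$ as a closed submanifold of $\mathbb C^n$, and choose a holomorphic retraction onto $U$ from a Stein neighborhood [DG]. The preimages $\Omega'_t$ of the sets $\Omega_t$ are domains of holomorphy.

For $s<t<\epsilon$, the Oka–Weil theorem shows that $K$ lies in the $\mathcal O(\Omega_t')$-hull of $M$. By the Cartan–Thullen theorem,
$$\operatorname{dist}(K,\mathbb C^n\setminus\Omega_t')=\operatorname{dist}(M,\mathbb C^n\setminus\Omega_t')\ge\operatorname{dist}(M,\mathbb C^n\setminus\Omega_s')>0 .$$
Hence $K$ lies in the interior of $\bigcap_{t>s}\Omega_t=\overline\Omega_s$. This interior is $\Omega_s$, since $\Omega_s$ is smoothly bounded. By compactness, $K\subset\Omega_t$ for some $t<s$, a contradiction. ∎

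*Proof of (b)⇔(d).* If (b) holds, restrict the function of (S1) to a small coordinate ball. By (S2), $M$ meets each smaller concentric closed ball in a polynomially convex set.

Conversely, assume (d) and let $E$ be totally disconnected. Split $E$ into finitely many disjoint compact sets, each in the interior of a closed coordinate ball which meets $M$ in a polynomially convex set. Using disjoint neighborhoods of these sets, we obtain:

- from (S1), a function $u_0$ as required in Lemma 2.3;
- a smooth function $\psi_0$ on $X$ which is strongly plurisubharmonic near $E\cup Q$.

Apply Lemma 2.3 with $N$ relatively compact in $\{L_{\psi_0}>0\}$. For large $C$, the function $\psi_0+Cu$ is strongly plurisubharmonic near $M$. Restrict $u$ to a small compact neighborhood of $M$. For small $\epsilon$, the set $U=\{u<\epsilon\}$ has the strongly plurisubharmonic exhaustion function $\psi_0+Cu+1/(\epsilon-u)$, so it is Stein. By (S2), $M=\{u=0\}$ is $\mathcal O(U)$-convex.

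This completes the proof of Theorem 1.1. ∎

## 5. The index of an isolated complex point

Under the weaker hypothesis of Theorem 1.4, the fibers need not be simply connected, and the geodesic tube may be only immersed. This is enough for our purpose. The boundary of the tube is a circle bundle over a disc, and its complex tangent lines define a connection. The holonomy of a contact connection has a definite sign; this is a familiar fact (see Eliashberg and Thurston [ET]), which we reprove below. We compare this sign with the index.

*Proof of Theorem 1.4.* Choose coordinates centered at $p$ in which $S$ is the graph of $f$ over $\{|z|<3\}$, with $f_{\bar z}\ne0$ for $z\neq0$. We may arrange that the given compact neighborhood of $p$ meets a closed bidisc exactly in
$$K=\{(z,f(z)):|z|\le2\}.$$
Then $K$ has a basis of Stein neighborhoods. Put $\xi=w-f(z)$.

By Lemma 2.1, there is a smooth plurisubharmonic function $b\ge0$ near $K$ which vanishes on $S$ and equals $|\xi|^2$ for $|z|\ge1/2$. Let $U$ be a Stein neighborhood of $K$ in the domain of $b$.

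Choose a smooth plurisubharmonic function $\varphi_1\ge0$ on $U$ which vanishes near $K$ and makes the metric $e^{2\varphi_1}(|dz|^2+|dw|^2)$ complete. A sufficiently rapidly increasing convex function of a plurisubharmonic exhaustion function will do.

Apply Proposition 3.2 with $W=U$, $\varphi_0=0$ and $u=\varphi_1+tb$. The fibers are complete, so $\operatorname{Exp}$ is defined on $\{|z|<2\}\times\mathbb C$. There is $A>0$, independent of $t$, such that
$$F=|\eta|+A|z|^2$$
is strongly plurisubharmonic in the pulled back complex structure for $|z|<3/2$ and $\eta\ne0$. The hypersurface
$$Y=\{F=1+4A,\ |z|<3/2\}$$
is a circle bundle over a disc, with fiber coordinate $\theta=\arg\eta$. Since $F_w\ne0$, its complex tangent lines project complex linearly and isomorphically to the $z$-plane. They define a connection on $Y$.

Let $\theta(\alpha)\in\mathbb R$, $0\le\alpha\le2\pi$, describe a horizontal lift of the circle $z=e^{i\alpha}$.

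*Step 1: every horizontal lift satisfies*
$$\theta(2\pi)<\theta(0).\tag{5.1}$$
The horizontal planes are the kernel of $\lambda=\operatorname{Im}\partial F|_Y$. We have $\lambda(\partial_\theta)>0$, and $d\lambda=i\partial\bar\partial F$ is positive on the horizontal planes.

Write $z=se^{i\alpha}$. Introduce a new fiber coordinate $\vartheta$ by parallel transport of $\theta$ from the central fiber along the radii. After multiplication by a positive function,
$$\lambda=d\vartheta+c(s,\alpha,\vartheta)\,d\alpha,\qquad c|_{s=0}=0 .$$
Positivity gives $c_s=d\lambda(\partial_s,\partial_\alpha-c\,\partial_\vartheta)>0$ for $s>0$. So $c>0$ at $s=1$, and $\vartheta$ strictly decreases along the lift. On the universal cover of $Y$, the coordinate $\theta$ is an increasing function of $\vartheta$ on the fiber over $z=1$. This proves (5.1).

*Step 2: for large $t$, some horizontal lift satisfies*
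$$\theta(2\pi)-\theta(0)\ge2\pi\bigl(I(p;S)-1\bigr).\tag{5.2}$$
For large $t$ and $|z|$ near $1$, the geodesic discs of radius $2+4A$ lie in the set $\{\varphi_1=0\}$, where the metric is $e^{2t|\xi|^2}|dw|^2$. On these discs $\arg\xi=\theta$ and
$$F=h_t(|\xi|)+A|z|^2,$$
with $h_t$ as in (4.1).

So over the unit circle, $Y$ is the torus $\xi=re^{i\theta}$, $z=e^{i\alpha}$, where $h_t(r)=1+3A$. We have $r\to0$ as $t\to\infty$, and $h_t'(r)\ge h_t(r)/r\ge1/r$. On this torus,
$$\partial|\xi|^2=\bar\xi\,d\xi+\bar\xi f_{\bar z}\,d\bar z-\xi\overline{f_{\bar z}}\,dz
=ir^2d\theta-2i\operatorname{Im}\bigl(\xi\overline{f_{\bar z}}\,dz\bigr).$$

Let $\gamma(\alpha)$ be a continuous argument of $f_{\bar z}(e^{i\alpha})$. The equation $\partial F=0$ for horizontal curves becomes
$$\frac{d\theta}{d\alpha}=\frac{2|f_{\bar z}|}{r}\cos(\theta+\alpha-\gamma)-\frac{2A}{r\,h_t'(r)} .$$
On the curve $\theta_0(\alpha)=\gamma(\alpha)-\alpha$, the right side is at least $2|f_{\bar z}|/r-2A$. For large $t$ this exceeds $\theta_0'(\alpha)$ for every $\alpha$.

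Hence the solution with $\theta(0)=\theta_0(0)$ cannot cross below $\theta_0$. Since $\theta_0(2\pi)-\theta_0(0)=2\pi(I(p;S)-1)$, we obtain (5.2).

Together, (5.1) and (5.2) give $I(p;S)<1$. ∎
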